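\documentclass[11pt,reqno,oneside]{amsart}
\usepackage[a4paper,total={6in,9in}]{geometry}
\usepackage{amssymb,mathrsfs}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\T}{\mathbb{T}^d}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cH}{\mathcal{H}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\eps}{\epsilon}
\DeclareMathOperator{\tr}{tr}
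\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Control of gravity water waves]{Global exact controllability of gravity water waves by a localized surface pressure}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{35Q35, 76B15, 93B05, 35R11}
\keywords{gravity water waves, exact controllability, Dirichlet-to-Neumann operator, unique continuation, Runge approximation, higher order linearization.}

\begin{abstract}
We prove that periodic water waves in infinite depth, without surface tension, can be driven exactly from any smooth state to any other smooth state with the same mean level. The time is arbitrarily short, and the control is a pressure on an arbitrarily small part of the free surface. The proof combines first and second order linearizations with the Runge approximation and the unique continuation property of the half Laplacian.
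\end{abstract}

\maketitle

\section{Introduction and main results}

We ask which gravity waves can be produced by applying a pressure to a small part of the surface of a liquid. The control theory of linear water waves goes back to Reid and Russell \cite{RR85}; see \cite{STW20,FL21} for more recent work. The first controllability theorem for the nonlinear equations is due to Alazard, Baldi and Han-Kwan \cite{ABH18}. They showed that small two-dimensional waves \emph{with surface tension} are exactly controllable by a localized pressure. Zhu \cite{Zhu20} treated higher dimensions under the geometric control condition. Bottom topography and constant vorticity were recently included by Haus and Pasquali \cite{HP26}, and hydroelastic waves by Wan and Yang \cite{WY26}. These results concern small data, in models where short waves travel fast.

Without surface tension, short waves travel slowly. The linearization at rest is the fractional wave equation $\partial_t^2\eta+g(-\Delta)^{1/2}\eta=0$, whose group velocity tends to zero at high frequency. This rules out the observability inequalities on which the results above depend. Alazard obtained boundary observability for small frequency localized gravity waves \cite{Ala18a}, as well as a stabilization result \cite{Ala18b}. To our knowledge, exact controllability of the nonlinear gravity wave system has remained open, even for small data, large time and one horizontal variable.

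The nonlocality of $(-\Delta)^s$ has been put to good use in inverse problems. Ghosh, Salo and Uhlmann \cite{GSU20} derived a strong Runge approximation from its unique continuation property; see also \cite{DSV17}, and \cite{KLW22} for the fractional wave equation. Kow, Ma and Sahoo \cite{KMS22} combined these two tools with higher order linearization to recover nonlinear terms in fractional heat and wave equations. There the second linearization contains a product of two solutions of the linear equation, and the Runge approximation lets one prescribe linear solutions almost freely from a small exterior set. In this article we apply this combination to the control problem.

Let $d\ge1$, $\T=\R^d/2\pi\mathbb Z^d$ and $g>0$. The fluid occupies $\{(x,y)\in\T\times\R: y<\eta(t,x)\}$. For a function $\Phi(x,y)$ we write
\[
\nu_\eta\Phi:=(\partial_y\Phi-\nabla\eta\cdot\nabla_x\Phi)|_{y=\eta}.
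\]
The Dirichlet-to-Neumann operator is $G(\eta)\psi:=\nu_\eta\phi$, where $\phi$ is the harmonic function of finite energy in the fluid with trace $\psi$. Thus $G(0)=(-\Delta)^{1/2}$. The gravity water wave system with surface pressure $P$ is
\begin{equation}\label{eq:ww}
\begin{cases}
\partial_t\eta=G(\eta)\psi,\\[2pt]
\partial_t\psi+\dfrac12|\nabla\psi|^2-\dfrac{(G(\eta)\psi+\nabla\eta\cdot\nabla\psi)^2}{2(1+|\nabla\eta|^2)}+g\eta=-P.
\end{cases}
\end{equation}
It conserves $\int\eta\,dx$, and an additive constant in $\psi$ does not affect the flow. Let $(V,B)$ be the horizontal and vertical velocity at the surface. The \emph{Taylor coefficient} is $a:=g+(\partial_t+V\cdot\nabla)B$. Our main result is the following.

\begin{thm}[Global exact controllability in any time]\label{thm:main}
Let $d\ge1$, $T>0$, and let $\omega\subset\T$ be a nonempty open set. Let $\eta_0,\psi_0,\eta_1,\psi_1\in C^\infty(\T)$ satisfy $\int\eta_0=\int\eta_1$. Then there exist $P\in C^\infty([0,T]\times\T)$ supported in $[0,T]\times\omega$ and a solution $(\eta,\psi)\in C^\infty([0,T]\times\T)^2$ of \eqref{eq:ww} such that
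\[
(\eta,\psi)|_{t=0}=(\eta_0,\psi_0),\qquad(\eta,\nabla\psi)|_{t=T}=(\eta_1,\nabla\psi_1).
\]
Moreover, $a>0$ on $[0,T]\times(\T\setminus\omega)$.
\end{thm}

The Cauchy theory for \eqref{eq:ww} requires $a>0$, and in general this cannot be kept inside $\omega$ (Appendix~\ref{sec:disc}). A proportional feedback in $\omega$ makes up for it, so that the control determines the trajectory.

\begin{cor}[Uniqueness of the controlled solution]\label{cor:unique}
Let $(\eta,\psi,P)$ be as in Theorem~\ref{thm:main}. There is $0\le\Theta\in C_c^\infty(\omega)$ such that $(\eta,\psi)$ is the only smooth solution $(\eta',\psi')$ of \eqref{eq:ww} with initial data $(\eta_0,\psi_0)$ and pressure $P+\Theta(\eta'-\eta)$.
\end{cor}

In contrast with \cite{ABH18,Zhu20}, we need no surface tension, no smallness and no geometric condition on $\omega$.

The proof starts from a \emph{relaxed} problem, in which the first equation of \eqref{eq:ww} is dropped. We construct a relaxed solution that carries every surface particle through $\omega$. Its first order linearization is exactly controllable: transport handles the high frequencies and unique continuation handles the low ones. By the Runge approximation, the defect in the dropped equation can be moved, up to a small error, into $\omega$. It is then a large source of mass, which a pressure cannot supply directly. We obtain it from the second order linearization, as the averaged product of a fast ripple with its own linear response.

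Several other ideas are borrowed. Linearizing around a flushing trajectory is Coron's return method \cite{Cor96,Gla00}. Harmonic approximation was used to move fluid particles in \cite{GH10}, and fast oscillating controls appear in \cite{AS05}. The mass flux of a ripple is the Stokes drift, whose effect on the mean flow was computed in \cite{LS62}. The Nash--Moser theorem was applied to water waves in \cite{Lan05} and to control problems in \cite{Bea05}.

Section~\ref{sec:forward} introduces a model equation and solves its linearization. Section~\ref{sec:runge} contains two Runge approximations. In Section~\ref{sec:control} we perform the linearizations and prove the main results. The relaxed solution is constructed in Section~\ref{sec:relaxed}. Appendix~\ref{sec:linear} gives the energy estimates, and Appendix~\ref{sec:disc} comments on the hypotheses.

\section{The forward problem near a relaxed solution}\label{sec:forward}

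\subsection{Relaxed solutions}

We replace $\omega$ by a ball $B_R=B(x_0,R)$, $R<1$, whose closure lies in the given set. Put $\Gamma:=\T\setminus\omega$ and $I:=[0,T]$. Let $\Pi$ be the projection onto functions of zero mean in $x$. A function is \emph{flat} at a given time if it vanishes to infinite order there. We fix a smooth $b:\R\to[0,1]$ with $b=0$ on $(-\infty,\frac13]$ and $b=1$ on $[\frac23,\infty)$.

For functions $\eta,\psi,n$ of $(t,x)$, set
\begin{gather*}
B=\frac{n+\nabla\eta\cdot\nabla\psi}{1+|\nabla\eta|^2},\qquad V=\nabla\psi-B\nabla\eta,\qquad D_t=\partial_t+V\cdot\nabla,\qquad a=g+D_tB,\\
\cB(\eta,\psi,n)=\psi_t+\tfrac12|\nabla\psi|^2-\tfrac12(1+|\nabla\eta|^2)B^2+g\eta .
\end{gather*}
Thus $(V,B)$ is the gradient at the surface of any function with trace $\psi$ and Neumann datum $n$. We omit $n$ when $n=\eta_t$. Denoting variations by dots, direct differentiation gives (compare \cite{Lan05})
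\begin{equation}\label{eq:dB}
\dot\cB=D_t(\dot\psi-B\dot\eta)+a\dot\eta-B(\dot n-\partial_t\dot\eta).
\end{equation}

\begin{defn}
A \emph{relaxed solution} on a time interval $J$ is a pair $(\eta,\psi)\in C^\infty(J\times\T)^2$ with $\cB(\eta,\psi)=0$ and $a>0$ on $J\times\Gamma$. It is \emph{flushing} if every integral curve of $V$ meets $\omega$.
\end{defn}

The next proposition is proved in Section~\ref{sec:relaxed}.

\begin{prop}\label{prop:relaxed}
Let $\eta_0,\psi_0\in C^\infty(\T)$ with $\int\eta_0=0$. There is a flushing relaxed solution $(\bar\eta,\bar\psi)$ on $I$ with initial value $(\eta_0,\psi_0)$ such that
\begin{enumerate}
\item $\int\bar\eta\,dx=0$ on $I$, and $\bar\eta_t-G(\bar\eta)\bar\psi$ is flat at $t=0$;
\item $\bar\eta=0$ and $\bar\psi$ is constant for $t\ge T_1:=3T/4$.
\end{enumerate}
\end{prop}

We fix this solution, and $0\le\Theta\in C_c^\infty(\omega)$ such that its Taylor coefficient satisfies $\bar a+\Theta>0$ on $I\times\T$.

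\subsection{Function spaces and families of operators}

We use tame Fr\'echet spaces and smooth tame maps as in \cite{Ham82}, together with the following two results.
\begin{itemize}
\item[(H1)] If a smooth tame family of invertible linear maps has a continuous tame family of inverses, then that family is smooth tame \cite[Theorem~II.3.1.1]{Ham82}.
\item[(H2)] Let $F$ be a smooth tame map from an open subset of a tame space to a tame space, and suppose its derivative has a smooth tame family of right inverses. Then near $F(u_0)$ it has a smooth tame right inverse taking $F(u_0)$ to $u_0$ \cite[Theorem~III.1.1.3]{Ham82}.
\end{itemize}
Whenever we use (H1), continuity follows from the tame estimates and the resolvent identity.

Our operators depend on $t$ and on a tuple $p$ of smooth functions, possibly Banach space valued, with $C^j$ norms $\|p\|_j$. The tuple stays in a small $\|\cdot\|_c$-neighborhood of a fixed $\bar p$, where the integer $c$ will be increased finitely many times. Put $M_j:=1+\|p\|_{c+j}$. By interpolation, $M_iM_j\le CM_{i+j}$.

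If $\cY$ is a Hilbert space on which translations in $x$ act unitarily, let $\cY^s:=(1-\Delta_x)^{-s/2}\cY$. A family $R:\cY_1\to\cY_2$ is called \emph{regular} if its iterated commutators $R^{(\alpha)}$ with $\partial_t,\partial_{x_1},\dots,\partial_{x_d}$ satisfy
\[
\sup_t\|R^{(\alpha)}\|\le C_\alpha M_{|\alpha|}\quad\text{for all }\alpha .
\]
Products of regular families are regular, and so are uniformly bounded inverses. After increasing $c$, a regular family is also regular from $\cY_1^s$ to $\cY_2^s$ for any given $s$. This follows by commuting derivatives, duality and interpolation. We say that $R$ has \emph{order} $m$ if it is regular from $\cY_1$ to $\cY_2^{-m}$, and that it is \emph{smoothing} if it has every order. For operators on $\T$, orders refer to $\cY_1=\cY_2=L^2$.

We flatten the fluid domain by $y=z+\eta(x)$, $z\le0$. Let $\tr$ be the trace on $z=0$, and let $\cH$ be the Hilbert space of locally $H^1$ functions with finite norm $(\|\nabla_{x,z}\phi\|_{L^2}^2+\|\tr\phi\|_{L^2}^2)^{1/2}$. With $X=\nabla_x-\nabla\eta\,\partial_z$, the Dirichlet form is
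\[
E_\eta(\phi,v)=\int(X\phi\cdot Xv+\phi_zv_z)\,dx\,dz=:\int\mathsf A\nabla\phi\cdot\nabla v .
\]
Fix $\rho\in C_c^\infty(B_{R/2}\setminus\overline{B_{R/4}})$ with $\int\rho=1$. Define the coercive operator $\cA_\eta:\cH\to\cH'$ and the operator $N_\eta$ by
\[
\langle\cA_\eta\phi,v\rangle=E_\eta(\phi,v)+\int\rho\tr\phi\int\rho\tr v,\qquad N_\eta=\tr\cA_\eta^{-1}\tr^* .
\]
Then $N_\eta^{-1}\psi=G(\eta)\psi+\rho\int\rho\psi$ and $G(\eta)N_\eta n=n-\rho\int n$. By a \emph{multiplier} we mean a smooth function that is constant for $z$ sufficiently negative.

\begin{lem}\label{lem:calculus}
Suppose that the $C^j$ norms of $\eta,f,f'$ are $O(M_j)$ for all $j$. Write $\cA=\cA_\eta$ and $N=N_\eta$.
\begin{enumerate}
\item[(a)] The operators $N$, $[N,f]$, $[[N,f],f']$, $N^{-1}$, $[N^{-1},f]$ have orders $-1,-2,-3,1,0$.
\item[(b)] If $\varkappa,\varkappa'$ are fixed multipliers in $(x,z)$ with disjoint supports, then $\Lambda=\varkappa\cA^{-1}\varkappa'$ satisfies
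$\|\partial_x^\alpha\circ(\partial_t^j\Lambda)\circ\partial_x^{\alpha'}\|_{\cH'\to\cH}\le CM_{j+|\alpha|+|\alpha'|}$.
\end{enumerate}
\end{lem}

\begin{proof}
The family $\cA:\cH\to\cH'$ is regular. Hence so are $\cA^{-1}$, $N:H^{-1/2}\to H^{1/2}$ and its inverse. For any multipliers $\varkappa,\varkappa'$, the forms of $[\cA,\varkappa]$ and $[[\cA,\varkappa],\varkappa']$ are
\begin{equation}\label{eq:comm}
\int\mathsf A\nabla\varkappa\cdot(\phi\nabla v-v\nabla\phi)\quad\text{and}\quad-2\int(\mathsf A\nabla\varkappa\cdot\nabla\varkappa')\phi v,
\end{equation}
up to smoothing terms of finite rank that come from $\rho$. Integration by parts in $x$ shows that they have orders $-1$ and $-2$ from $\cH$ to $\cH'$. Extend $f,f'$ to multipliers by a cutoff in $z$. Then (a) follows from $[\cA^{-1},\varkappa]=-\cA^{-1}[\cA,\varkappa]\cA^{-1}$ and the same identity for $N^{-1}$.

For (b), let $m=|\alpha|+|\alpha'|$. Choose multipliers $\varkappa=\varkappa_0,\dots,\varkappa_m$ with $\varkappa_{i+1}=1$ near $\supp\varkappa_i$ and $\varkappa_m\varkappa'=0$. The first form in \eqref{eq:comm} is local, so
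\[
\varkappa_i\cA^{-1}\varkappa'=R_i\,\varkappa_{i+1}\cA^{-1}\varkappa'+\cA^{-1}F_i\cA^{-1}\varkappa',
\]
with $R_i$ of order $-1$ on $\cH$ and $F_i$ a fixed smoothing operator. After iteration, each term contains either $m$ factors of order $-1$ or one of the $F_i$. Commute one $x$-derivative onto each factor of order $-1$, or all of them onto $F_i$, and use $M_iM_j\le CM_{i+j}$.
\end{proof}

Time is only a parameter in this lemma, so the same bounds hold for derivatives in further parameters. Applied to $p+s_1\dot p_1+\dots+s_l\dot p_l$, they give tame estimates for derivatives of every order with respect to $p$.

We also need a shape derivative formula. Let $\dot E[m]$ be the derivative at $s=0$ of the Dirichlet form in the coordinates $y=z+\eta+s\,m(x,z)$, that is,
\[
\dot E[m](\phi,v)=\int m_z(X\phi\cdot Xv-\phi_zv_z)-Xm\cdot(\phi_zXv+v_zX\phi).
\]
If $\phi$ is smooth and $X\cdot X\phi+\phi_{zz}=0$ near $\supp m$, then with $Y=mX\phi$,
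\begin{equation}\label{eq:hadamard}
\dot E[m](\phi,v)+E_\eta(m\phi_z,v)=\int(Y_z\cdot\nabla_xv-v_z\nabla_x\cdot Y)=\int_{\T}\tr Y\cdot\nabla\tr v .
\end{equation}

\subsection{A model equation}

In the model equation the surface is held fixed on a small ball, where the ripple will later be placed. The effect of the ripple is represented by parameters.

Let $\omega_j:=B(x_0,j\delta)$, where $0<\delta<R/16$ will be fixed in Lemma~\ref{lem:system}. Take $\chi\in C_c^\infty(\omega_4;[0,1])$ with $\chi=1$ on $\omega_3$, and set
\[
\cC\xi:=\xi-\chi\xi+\rho\int\chi\xi .
\]
The function $\cC\xi$ vanishes on $\omega_3$, equals $\xi$ outside $B_{R/2}$, and has the same mean as $\xi$. Let $Q:=\omega_2\times(-1,0]$. The parameters are triples $q=(\Phi,S,\ell)$, smooth in $t\in I$ and flat at $0$ and $T$, where
\begin{itemize}
\item $\Phi\in C^\infty(I\times\T\times[-L,L])$, with $L=2+\sup|\bar\eta|$;
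\item $S(t):\cH\to\cH'$ is bounded and symmetric, $\ell(t)\in\cH'$, and both annihilate the functions that vanish on $Q$.
\end{itemize}
For small $S$ define
\begin{equation}\label{eq:T}
\cT(\eta,n;\Phi,S,\ell):=\Phi|_{y=\eta}+\tr\phi,\qquad(\cA_\eta+S)\phi=\tr^*(n-\nu_\eta\Phi)+\ell .
\end{equation}
Outside $B_{R/2}$, the potential $\Phi+\phi$ has Neumann datum $n$. If $S=\ell=0$ and $\int n=0$, its Neumann datum is $n+\rho\int\nu_\eta\Phi$ on all of $\T$.

When $(S,\ell)\neq0$ we only use $\cT$ outside $\omega_3$. Let $\chi_1$ be a cutoff equal to $1$ outside $\omega_3$ and to $0$ near $\overline{\omega_2}$. For a multiplier $\varkappa$ equal to $1$ on $Q$ and supported close to $Q$, we have $\ell=\varkappa\ell$ and
\begin{equation}\label{eq:resolvent}
(\cA_\eta+S)^{-1}=\cA_\eta^{-1}-\cA_\eta^{-1}\varkappa S'\varkappa\cA_\eta^{-1},\qquad S'=S(1+\cA_\eta^{-1}S)^{-1}.
\end{equation}
By Lemma~\ref{lem:calculus}, $\chi_1\cT$ is therefore a smooth tame map into $C^\infty(I\times\T)$, and so is $\cT(\eta,n;\Phi,0,0)$. Setting $N_\eta^S:=\tr(\cA_\eta+S)^{-1}\tr^*$, we also see that $\chi_1(N^S_\eta-N_\eta)\chi_1$ is smoothing.

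We now choose the reference parameter $\bar q=(\bar\Phi,0,0)$. By Borel's lemma there is a smooth $\bar\Phi$ such that
\begin{equation}\label{eq:barPhi}
\bar\Phi|_{y=\bar\eta}=N_{\bar\eta}\big(G(\bar\eta)\bar\psi-\bar\eta_t\big),\qquad\nu_{\bar\eta}\bar\Phi=0,\qquad\Delta_{x,y}\bar\Phi=O(|y-\bar\eta|^\infty).
\end{equation}
By Proposition~\ref{prop:relaxed}, the Borel sum is flat at $t=0$ and vanishes for $t\ge T_1$. Fix also $\beta_0\in C^\infty(\T)$, equal to $0$ near $\overline{B_{R/2}}$ and to $1$ outside $B_{3R/4}$, and a smooth $\Psi(t,x,y)$ with $\Psi|_{y=\bar\eta}=\beta_0$ and $\nu_{\bar\eta}\Psi=0$.

Let $\cE$ be the space of functions in $C^\infty(I\times\T)$ that have zero mean in $x$ and are flat at $0$ and $T$. For $\xi\in\cE$ and $p=(\xi,q)$ near $\bar p=(0,\bar q)$, put
\begin{gather*}
\zeta=\bar\eta+\xi,\qquad\eta=\bar\eta+\cC\xi,\qquad n=\zeta_t+\rho\int\nu_\zeta\Phi,\\
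u_1=\cT(\zeta,\zeta_t;\Phi,0,0),\qquad u_2=\cT(\eta,\eta_t;\Phi,S,\ell),\qquad u_3=\cT(\zeta,0;\Psi,0,0),\\
\psi=u_1+b(u_3)(u_2-u_1),
\end{gather*}
and
\begin{equation}\label{eq:F}
\cF(\xi,q):=\Pi\big[\cB(\zeta,\psi,n)-\cB(\bar\eta,\bar\psi)+\Theta\xi\big].
\end{equation}
We glue with $b(u_3)$, instead of a fixed cutoff, because its extension to the fluid has zero normal derivative.

At $\bar p$ we have $u_3=\beta_0$ and $u_1=u_2=\bar\psi-\int\rho\bar\psi$. We keep $p$ so close to $\bar p$ that $|u_3-\beta_0|<\frac16$ and $a+\Theta$ has a positive lower bound. Set
\[
\beta:=b(u_3),\qquad\beta':=b'(u_3)(u_2-u_1).
\]
Both functions vanish on a fixed neighborhood of $\overline{B_{R/2}}$, and $(\beta,\beta')=(1,0)$ outside $B_{3R/4}$. In particular,
\begin{equation}\label{eq:outside}
(\zeta,\psi,n)=(\eta,u_2,\eta_t)\quad\text{outside }B_{3R/4}.
\end{equation}
The map $\cF$ is smooth tame and local in time, and $\cF(\bar p)=0$. Hence it takes values in $\cE$.

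\subsection{Well-posedness for the linear equation}

Let $\cL=\cL(p)$ be the derivative of $\cF$ with respect to $\xi$. It is local in time, so it acts on every smooth $\sigma(t,x)$ of zero mean. By \eqref{eq:dB},
\begin{equation}\label{eq:L}
\cL\sigma=\Pi\Big[D_tw+(a+\Theta)\sigma-B\rho\int(\Delta\Phi)|_\zeta\,\sigma\Big],\qquad w:=\dot\psi-B\sigma .
\end{equation}
Here we used that the variation of $\nu_\zeta\Phi$ is $(\Delta\Phi)|_\zeta\,\sigma-\nabla\cdot(\sigma\,(\nabla_x\Phi)|_\zeta)$. Write $N=N_\zeta$, $G=G(\zeta)$ and $\cV:=L^2\times H^{1/2}$.

\begin{lem}\label{lem:system}
Let $\delta$ be small and let $p$ be close to $\bar p$. For $\sigma,f$ of zero mean, the equation $\cL\sigma=f$ is equivalent, through $U=(\sigma,\Pi w)$, to a system
\begin{equation}\label{eq:system}
D_tU=\begin{pmatrix}0&1\\-1&0\end{pmatrix}\cK U+RU+\begin{pmatrix}0\\f\end{pmatrix},\qquad\cK=\begin{pmatrix}a+\Theta&0\\0&N^{-1}\end{pmatrix}.
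\end{equation}
Here $R$ is regular on $\cV$, and the system conserves the mean of $U$.
\end{lem}

\begin{proof}
Let $(V_i,B_i)$ be the gradient at the surface of the potential defining $u_i$. Differentiate \eqref{eq:T} and use \eqref{eq:hadamard} with $m=\dot\eta=\cC\sigma$. Since $\dot\eta\phi_z$ vanishes on $Q$, we obtain
\begin{equation}\label{eq:w2}
w_2:=\dot u_2-B_2\dot\eta=N^S_\eta\Big[\partial_t\dot\eta+\nabla\cdot(V_2\dot\eta)-(\Delta\Phi)|_\eta\,\dot\eta-\rho\int\rho\dot\eta\tr\phi_z\Big].
\end{equation}
The bracket vanishes on $\omega_3$. The same formula holds for $w_i:=\dot u_i-B_i\sigma$, $i=1,3$, with $N$, $\zeta$, $\sigma$ in place of $N^S_\eta$, $\eta$, $\dot\eta$. For $i=3$ it has $\Psi$ in place of $\Phi$ and no time derivative.

Outside $B_{R/2}$ the three Neumann data are $\zeta_t,\zeta_t,0$. As $(V,B)$ is linear in $(\nabla\psi,n)$, we get $V=V_1+\beta(V_2-V_1)+\beta'V_3$, and likewise for $B$. Consequently
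\[
w=w_1+\beta(w_2-w_1)+\beta'w_3 .
\]
The coefficients of $\cA_\zeta-\cA_\eta$ are supported over $\overline{B_{R/2}}$. By Lemma~\ref{lem:calculus}(b), the resolvent identity and \eqref{eq:resolvent}, the operators $\beta(N_\eta^S-N)\chi_1$ and $\beta N(\cC-1)$ are smoothing. Commuting $\beta$ and $\beta'$ with $N$, we find $w=\mathcal M\sigma_t+\mathcal W\sigma$, where
\[
\mathcal M=N+\beta(N^S_\eta\cC-N),\qquad\mathcal W-N(V\cdot\nabla)\ \text{ has order }-1 .
\]
On functions of zero mean, $G\mathcal M=1+K_0$, where $K_0:=G\beta(N^S_\eta\cC-N)$ is smoothing.

At $\bar p$ we have $K_0=G\beta N(\cC-1)$, and $G,\beta,N$ do not depend on $\delta$. Since $(\cC-1)h$ is supported in $\overline{B_{R/2}}$,
\[
\|K_0h\|_{L^\infty}\le C\|(\cC-1)h\|_{L^2}\le C\delta^{d/2}\|h\|_{L^\infty},
\]
with $C$ independent of $\delta$. Fix $\delta$ so that $C\delta^{d/2}<1$. Then $1+K_0$ is injective on $L^2$, hence invertible by the Fredholm alternative. It stays uniformly invertible for $t\in I$ and $p$ near $\bar p$, and $(1+K_0)^{-1}-1$ is smoothing. With $\mathrm w=\Pi w$, the equation $\cL\sigma=f$ is thus equivalent to
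\[
(1+K_0)\sigma_t=G(\mathrm w-\mathcal W\sigma),\qquad
\mathrm w_t+\Pi\Big[V\cdot\nabla\mathrm w+(a+\Theta)\sigma-B\rho\int(\Delta\Phi)|_\zeta\,\sigma\Big]=f .
\]
This has the form \eqref{eq:system}. It conserves means because the range of $G$ consists of functions of zero mean.
\end{proof}

Let $\|U\|_{(m)}:=\sum_{|\alpha|\le m}\sup_t\|\partial^\alpha_{t,x}U(t)\|_\cV$ and $\|f\|_{(m)}:=\|(0,f)\|_{(m)}$. The following result is proved in Appendix~\ref{sec:linear}.

\begin{prop}[Well-posedness]\label{prop:linear}
For $f\in\cE$, the equation $\cL\sigma=f$ has a unique smooth solution $\sigma^-$ flat at $0$, and a unique smooth solution $\sigma^+$ flat at $T$. Both are smooth tame functions of $(p,f)$, and
\begin{equation}\label{eq:tame}
\|U^\pm\|_{(m)}\le C_m\sum_{j\le m}M_{m-j}\|f\|_{(j)} .
\end{equation}
Every smooth solution of \eqref{eq:system} satisfies $\|U\|_{(0)}\le C(\|U(t_0)\|_\cV+\|f\|_{(0)})$ on any subinterval of $I$ containing $t_0$.
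\end{prop}

We write $\sigma^h:=\sigma^--\sigma^+$ and $U^h:=U^--U^+$. These solve the homogeneous equation.

\section{The Runge approximation}\label{sec:runge}

We begin with the periodic version, for $s=\frac12$, of the unique continuation property used in \cite{GSU20,KMS22}.

\begin{lem}[Antilocality]\label{lem:ucp}
If $v\in\mathscr D'(\T)$ and $v=(-\Delta)^{1/2}v=0$ in a nonempty open set, then $v=0$.
\end{lem}

\begin{proof}
The harmonic extension of $v$ to $y<0$ has zero Cauchy data on that set. Its continuation by zero is harmonic across the set, so it vanishes identically by analyticity.
\end{proof}

For $p=\bar p$ and $f\in\cE$, let $\cZ f:=U^-(T)=U^h(T)$ be the final state produced by $f$.

\begin{prop}\label{prop:runge1}
For each $f\in\cE$, the state $\cZ f$ lies in the $\cV$-closure of $\{\cZ\Pi P:P\in C_c^\infty((0,T)\times\omega)\}$.
\end{prop}

\begin{proof}
Let $\Lambda\in\cV'$ annihilate this set. By the Hahn--Banach theorem it is enough to prove that $\Lambda\cZ f=0$. The distribution $v:\varphi\mapsto\Lambda\cZ\Pi\varphi$ on $(0,T)\times\T$ has zero mean in $x$ and vanishes for $x\in\omega$.

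Let $\sigma\in C_c^\infty((T_1,T)\times(\T\setminus\overline{B_{R/2}}))$ have zero mean. Then $\cC\sigma=\sigma$, and the reference solution is at rest for these times. Hence $\cL\sigma=\Pi[N_0\sigma_{tt}+(g+\Theta)\sigma]$. Since $\cZ\cL\sigma=0$ and $\Theta v=0$, there is a distribution $c(t)$ such that
\[
N_0v_{tt}+gv=c(t)\quad\text{in }(T_1,T)\times(\T\setminus\overline{B_{R/2}}).
\]
Over $\omega\setminus\overline{B_{R/2}}$, both $N_0v_{tt}-c$ and $(-\Delta)^{1/2}(N_0v_{tt}-c)=v_{tt}$ vanish. After testing in time, Lemma~\ref{lem:ucp} gives $N_0v_{tt}=c$ on $(T_1,T)\times\T$. Therefore $v=0$ there.

Let $\varsigma(t)$ pass from $0$ to $1$ inside $(T_1,T)$. Then $f':=\cL(\varsigma\sigma^h)$ has compact support in $(T_1,T)\times\T$, and $\cZ f'=\cZ f$. So $\Lambda\cZ f=v(f')=0$.
\end{proof}

The second approximation is the classical one for harmonic functions, with time as a parameter. Let $\mathscr P$ be the space of real finite sums $\sum_{j\in\mathbb Z^d}c_j(t)e^{|j|y+ij\cdot x}$ with $c_j\in C_c^\infty(0,T)$.

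\begin{prop}\label{prop:runge2}
Let $\Phi$ be smooth, zero near $t=0$ and $t=T$, and harmonic in $(x,y)$ for $|y-\bar\eta|<\eps$. On the set $\{t\in I,\ x\notin\omega_{1/2},\ |y-\bar\eta|\le\eps/2\}$, the function $\Phi$ is a $C^\infty$ limit of elements of $\mathscr P$.
\end{prop}

\begin{proof}
Fix $t_0$ and let $K=\{x\notin\omega_{1/4},\ |y-\bar\eta(t_0,x)|\le3\eps/4\}$. Its complement in $\T\times\R$ is connected through the window $\omega_{1/4}$. Let $\mu$ be a measure on $K$ that annihilates every $e^{|j|y+ij\cdot x}$. Define a solution of $\Delta v=\mu$ by its Fourier coefficients in $x$:
\[
\hat v_j(y)=-\frac1{2|j|}\int e^{-|j||y-y'|}\,d\hat\mu_j(y')\quad(j\ne0),\qquad\hat v_0(y)=\int(y'-y)_+\,d\hat\mu_0(y').
\]
Then $v=0$ for large $y$, and by unique continuation $v=0$ outside $K$. If $h$ is a test function that is harmonic near $K$, it follows that $\int h\,d\mu=\langle v,\Delta h\rangle=0$. By the Hahn--Banach theorem, $h$ is a uniform limit on $K$ of combinations of the exponentials.

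For $t$ near $t_0$, the function $\Phi(t)$ is therefore a smooth curve in the closed span of the exponentials in $C(K)$. Approximate this curve in $C^m$ by a polynomial in $t$, and then approximate its coefficients. Interior estimates give convergence of the spatial derivatives. A partition of unity in $t$ completes the proof.
\end{proof}

\section{The control problem for the gravity water wave system}\label{sec:control}

\subsection{First order linearization}

Let $\cE_\omega$ be the space of smooth functions on $I\times\T$ that vanish on $I\times\Gamma$ and are flat at $0$ and $T$. The spaces $\cE$, $\cE_\omega$ and the space of parameters are tame, by Seeley extension and Fourier series (see \cite[Section~II.1.3]{Ham82}).

\begin{prop}\label{prop:first}
For $p$ near $\bar p$, the map $\mathcal D:\cE\times\cE_\omega\to\cE$ defined by $\mathcal D(\sigma,P)=\cL\sigma+\Pi P$ has a smooth tame family of right inverses.
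\end{prop}

\begin{proof}
\textbf{Step 1: A transported cutoff.} Since the reference solution is flushing, by compactness there is $0\le h_0\in C_c^\infty((0,T)\times\omega)$ whose integral along each of its integral curves is at least $1$. Solve $D_t\theta'=h_0$ with $\theta'(0)=0$, and set $\theta=1-b(\theta')$. This is a smooth tame function of $p$ (Appendix~\ref{sec:linear}). For $p$ near $\bar p$ it equals $1$ on a fixed neighborhood of $t=0$ and $0$ on a fixed neighborhood of $t=T$. Also $\supp D_t\theta\subset\supp h_0$.

Fix a cutoff $\kappa(x)$ equal to $1$ on $\Gamma$, whose support avoids $\overline{B_{3R/4}}$ and the projection of $\supp h_0$. For $f\in\cE$ put
\[
\sigma=\sigma^++\Pi(\theta\sigma^h),\qquad\mathfrak e=\cL\sigma-f=\cL\Pi(\theta\sigma^h),\qquad\mathcal Pf=(\sigma,-(1-\kappa)\mathfrak e).
\]
We have $\sigma=\sigma^-$ near $0$ and $\sigma=\sigma^+$ near $T$, so $\mathfrak e$ vanishes near both ends. Thus $\mathcal Pf\in\cE\times\cE_\omega$, and
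\[
\mathcal D\mathcal Pf=f+Kf,\qquad Kf:=\Pi(\kappa\mathfrak e).
\]

\textbf{Step 2: Gain of half a derivative.} We claim that
\begin{equation}\label{eq:gain}
Kf=\mathcal RU^h,\quad\text{with }\mathcal R\text{ regular from }\cV\text{ to }H^1 .
\end{equation}
Let $\equiv$ denote equality modulo operators $\sum_{j\le2}R_j\partial_t^j$ with smoothing $R_j$. These are acceptable in \eqref{eq:gain}, because $\partial_tU^h=\mathcal GU^h$ with $\mathcal G$ of order $1$ on $\cV$.

Outside $B_{3R/4}$ we have $w=w_2$, and there the bracket in \eqref{eq:w2} equals $(D_t+c_0)\sigma$ with $c_0=\nabla\cdot V-(\Delta\Phi)|_\zeta$. Lemma~\ref{lem:calculus}(b) therefore gives
\[
\kappa\cL\Pi\equiv\kappa\big(D_tN(D_t+c_0)+a+\Theta\big).
\]
Since $\cL\Pi\sigma^h=0$, we have $\kappa\mathfrak e=[\kappa\cL\Pi,\theta]\sigma^h$. As $D_t\theta$ is supported away from $\supp\kappa$,
\[
[\kappa\cL\Pi,\theta]\equiv\kappa D_t[N,\theta](D_t+c_0).
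\]
Let $Z=(D_t+c_0)\sigma^h$ and $U^h=(\sigma^h,\mathrm w^h)$. By \eqref{eq:system}, $Z=N^{-1}\mathrm w^h+R'U^h$ and $D_t\mathrm w^h=R''U^h$, with $R',R''$ regular from $\cV$ to $L^2$. By Lemma~\ref{lem:calculus}(a), $[D_t,N^{-1}]$ has order $1$. So the maps $U^h\mapsto Z$ and $U^h\mapsto D_tZ$ are regular from $\cV$ to $H^{-1}$. Finally,
\[
D_t[N,\theta]Z=[N,\theta]D_tZ+[D_t,[N,\theta]]Z,
\]
and both $[N,\theta]$ and $[D_t,[N,\theta]]$ have order $-2$. This proves \eqref{eq:gain}.

We draw two consequences. First, the functions $Kf$ with $\|f\|_{(0)}\le1$ and $p$ near $\bar p$ are bounded in $C(I;H^1)\cap C^1(I;L^2)$ and supported in a fixed compact subinterval of $(0,T)$. They form a set $\mathscr K$ that is precompact for $\|\cdot\|_{(0)}$.

Second, let $|\alpha|=m\ge1$. Using $\partial_tU^h=\mathcal GU^h$ if $\partial^\alpha$ is a pure time derivative, we get
\[
\|\partial^\alpha U^h\|_{\cV^{-1}}\le C\sum_{j<m}M_{m-j}\|U^h\|_{(j)} .
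\]
Moreover, $\|\mathcal R\partial^\alpha U^h\|_{H^{1/2}}\le C\|\partial^\alpha U^h\|_{\cV^{-1/2}}\le\eps\|\partial^\alpha U^h\|_\cV+C_\eps\|\partial^\alpha U^h\|_{\cV^{-1}}$ for every $\eps>0$. With the Leibniz rule and \eqref{eq:tame}, this yields
\begin{equation}\label{eq:Km}
\|Kf\|_{(m)}\le\tfrac12\|f\|_{(m)}+C_m\sum_{j<m}M_{m-j}\|f\|_{(j)},\qquad m\ge1 .
\end{equation}

\textbf{Step 3: The low frequencies.} The range of $\mathcal D(\bar p)$ is dense in $\cE$ for $\|\cdot\|_{(0)}$. Indeed, given $f$, Proposition~\ref{prop:runge1} provides $f'=f-\Pi P$ with $\cZ f'$ as small as we wish. Then $f+Kf'$ belongs to the range, and $\|Kf'\|_{(0)}\le C\|\cZ f'\|_\cV$ by \eqref{eq:gain} and Proposition~\ref{prop:linear}.

A fine partition of unity in $t$ and a Fourier truncation in $x$ give finitely many $\|\cdot\|_{(0)}$-bounded functionals $\lambda_i$ and functions $f_i\in\cE$ such that
\[
\sup_{h\in\mathscr K}\Big\|h-\sum_i\lambda_i(h)f_i\Big\|_{(0)}<\tfrac14 .
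\]
By density we may take $f_i=\mathcal D(\bar p)(\sigma_i,P_i)$. Set $\mathcal P'f=\mathcal Pf-\sum_i\lambda_i(Kf)(\sigma_i,P_i)$. Then $\mathcal D\mathcal P'=1+K'$, where
\[
K'f=Kf-\sum_i\lambda_i(Kf)\,\mathcal D(p)(\sigma_i,P_i).
\]
For $p$ near $\bar p$ we have $\|K'f\|_{(0)}\le\frac12\|f\|_{(0)}$, and $K'$ also satisfies \eqref{eq:Km}. By induction on $m$, the Neumann series for $(1+K')^{-1}f$ converges in every norm, and its sum is bounded by the right side of \eqref{eq:tame}. Interpolation and (H1) show that $\mathcal P'(1+K')^{-1}$ is smooth tame.
\end{proof}

\begin{cor}\label{cor:NM}
There are $m,C,\eps_0$ such that for every parameter $q$ with $\|q-\bar q\|_m\le\eps_0$ there exist $\xi\in\cE$ and $P\in\cE_\omega$ with
\[
\cF(\xi,q)+\Pi P=0,\qquad\|\xi\|_c\le C\|q-\bar q\|_m .
\]
\end{cor}

\begin{proof}
Apply (H2) to $(\xi,P,q)\mapsto(\cF(\xi,q)+\Pi P,q)$ at $(0,0,\bar q)$. The estimate holds because the resulting right inverse is $C^1$.
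\end{proof}

\subsection{Second order linearization}

Fix $\Phi^*\in\mathscr P$ and $\gamma\in C_c^\infty((-\frac12,0])$ with $\gamma=1$ near $0$. Let $\cH_0$ consist of the elements of $\cH$ that vanish outside $Q$.

Suppose that $r\in C_c^\infty((0,T)\times\omega_1)$ is small in $C(I;C^1)$. Let $E_Q^r$ be the Dirichlet form over $Q$ in the coordinates $y=z+\bar\eta+\gamma(z)r$. For $v\in\cH$, define $\pi^rv$ by
\[
\pi^rv-v\in\cH_0,\qquad E^r_Q(\pi^rv,v')=0\quad\text{for all }v'\in\cH_0 .
\]
The fluid outside $Q$ sees the ripple $r$ only through
\[
\cS[r](v,v'):=E^r_Q(\pi^rv,\pi^rv'),\qquad\cI[r]v:=\int_{\omega_2}n^r\tr\pi^rv,
\]
where $n^r:=\partial_t(\bar\eta+r)-\nu_{\bar\eta+r}\Phi^*$. Both expressions vanish if $v=0$ on $Q$, and both depend only on the class of $v$ modulo $\cH_0$.

\begin{prop}[Ripples produce any source]\label{prop:second}
Let $h\in C_c^\infty((0,T)\times\omega_1)$ have zero mean in $x$. There are $r^k\in C_c^\infty((0,T)\times\omega_1)$ of zero mean, tending to $0$ in $C(I;C^1)$, such that
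\[
\cS[r^k]\to\cS[0],\qquad\cI[r^k]\to\cI[0]+\int h\tr\pi^0(\cdot)
\]
in operator norm as $k\to\infty$, uniformly on $I$ together with all time derivatives.
\end{prop}

\begin{proof}
Let $e_1,\dots,e_d$ be the standard basis of $\R^d$ and put $e_{d+j}=-\sqrt2\,e_j$. Real amplitudes $A_1,\dots,A_{2d}\in C_c^\infty((0,T)\times\omega_1)$ will be chosen in Step 4. For $\vartheta\in\mathbb T^{2d}$, let
\[
r_j=\frac{e_j\cdot\nabla}{ik|e_j|^2}\big(A_je^{ike_j\cdot x}\big)=(A_j+O(k^{-1}))e^{ike_j\cdot x},\qquad r=k^{-3}\re\sum_{j=1}^{2d}r_je^{i\vartheta_j}.
\]
We obtain $r^k$ by setting every $\vartheta_j$ equal to $-k^6t$. Until then we treat $\vartheta$ as an independent variable, and in $n^r$ we replace $\partial_tr$ by $\partial_tr-k^6\partial_\vartheta r$, where $\partial_\vartheta=\sum_j\partial_{\vartheta_j}$. Write $F(t,\vartheta)=(\cS[r],\cI[r])$. All estimates below also hold for the $t$-derivatives at fixed $\vartheta$.

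\textbf{Step 1: Only the average in $\vartheta$ matters.} Take a smooth $\varkappa$ with compact support in $Q$, equal to $1$ near $\overline{\omega_1}\times[-\frac12,0]$. For small $s\in\R^d$, the map $\tau_s(x,z)=(x+\varkappa(x,z)s,z)$ is a diffeomorphism, and $v\circ\tau_s-v\in\cH_0$. Hence $F$ is unchanged when the coefficient matrix of $E_Q^r$ and the density $n^r$ are pulled back by $\tau_s$.

Where the ripple is present, $\tau_s$ is a translation. It shifts the slowly varying coefficients by $s$ and each phase $\vartheta_j$ by $ke_j\cdot s$. At the phases $\vartheta_j-ke_j\cdot s$, the pulled back matrix and density thus have derivatives in $(t,s,\vartheta)$ of size $O(1)$ and $O(k^3)$ in $L^\infty$, respectively. By the Lax--Milgram lemma, $F$ depends smoothly on the matrix in $L^\infty$, and it is affine in the density. Therefore every derivative of
\[
(t,s,\vartheta)\mapsto F\big(t,(\vartheta_j-ke_j\cdot s)_j\big)
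\]
is $O(k^3)$. For the Fourier coefficients in $\vartheta$ this means
\[
\Big(k\Big|\sum_jl_je_j\Big|\Big)^{m_1}|l|^{m_2}\,\|\partial_t^{m_3}\hat F_l\|\le Ck^3\qquad(l\in\mathbb Z^{2d})
\]
for all $m_1,m_2,m_3$. Since $\sqrt2$ is a quadratic irrational, $|\sum_jl_je_j|\ge C^{-1}|l|^{-1}$ for $l\neq0$. So $F$ differs from its average by $O(k^{-\infty})$, with all derivatives. This remains true after the substitution $\vartheta_j=-k^6t$.

\textbf{Step 2: Expansion.} As $\|r\|_{C^1_x}=O(k^{-2})$, we have $\cS[r]=\cS[0]+O(k^{-2})$ and $\pi^r=\pi^0+\pi'[r]+O(k^{-4})$, with $\pi'[r]$ linear in $r$. Also $n^r=n^0-k^6\partial_\vartheta r+O(k^{-2})$ and $k^6\partial_\vartheta r=O(k^3)$. Hence
\[
\cI[r]v=\cI[0]v-k^6\int\partial_\vartheta r\,\tr(\pi^0v+\pi'[r]v)+O(k^{-1})\|v\| .
\]
The term linear in $r$ has zero average. The average of the quadratic term is
\begin{equation}\label{eq:quadratic}
\frac12\re\sum_ji\int\overline{r_j}\,\tr\pi'[r_j]v,
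\end{equation}
where $\pi'$ and the forms are extended complex linearly.

\textbf{Step 3: The product term.} The function $\phi=\pi^0v$ is harmonic in $Q$ with zero Neumann datum on top. By elliptic regularity, it is smooth away from the sides and the bottom of $Q$, with bounds $O(\|v\|)$. Its horizontal velocity $V_\phi=\tr X\phi$ satisfies
\[
\nabla\tr\phi=\mathfrak gV_\phi,\qquad\mathfrak g:=\mathrm{Id}+\nabla\bar\eta\otimes\nabla\bar\eta .
\]
By \eqref{eq:hadamard}, $\pi'[r_j]v=\gamma r_j\phi_z+W_j$, where $W_j\in\cH_0$ solves
\[
E_Q^0(W_j,v')=-\int r_jV_\phi\cdot\nabla\tr v'\qquad(v'\in\cH_0).
\]
The term $\gamma r_j\phi_z$ contributes nothing to \eqref{eq:quadratic}, because $|r_j|^2\phi_z$ is real. Let $Z_j\in\cH_0$ solve $E_Q^0(Z_j,v')=\int\overline{r_j}\tr v'$ for all $v'\in\cH_0$. Then
\begin{equation}\label{eq:dual}
\int\overline{r_j}\tr W_j=-\int r_jV_\phi\cdot\nabla\tr Z_j .
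\end{equation}
Define
\[
\lambda_j=\big((1+|\nabla\bar\eta|^2)|e_j|^2-(e_j\cdot\nabla\bar\eta)^2\big)^{1/2},\quad\mu_j=\frac{\lambda_j-ie_j\cdot\nabla\bar\eta}{1+|\nabla\bar\eta|^2},\quad\tilde Z_j=\frac{\overline{r_j}}{k\lambda_j}e^{k\mu_jz}\gamma(z).
\]
We have $(ie_j+\mu_j\nabla\bar\eta)^2+\mu_j^2=0$ and $(1+|\nabla\bar\eta|^2)\mu_j+ie_j\cdot\nabla\bar\eta=\lambda_j$. Hence the Laplacian of $\tilde Z_j$ is $O(e^{-k|z|/C})$, and its Neumann datum is $\overline{r_j}+O(k^{-1})$. Since $\sup_z\|v'(\cdot,z)\|_{L^2}\le C\|v'\|_\cH$ on $\cH_0$, both errors are $O(k^{-1})$ in $\cH_0'$. Thus $\|Z_j-\tilde Z_j\|_\cH=O(k^{-1})$. Because $\|r_jV_\phi\|_{H^{1/2}}=O(k^{1/2})\|v\|$, the right side of \eqref{eq:dual} equals
\[
i\int A_j^2\,\frac{e_j\cdot V_\phi}{\lambda_j}+O(k^{-1/2})\|v\| .
\]
Now $e_{d+j}/\lambda_{d+j}=-e_j/\lambda_j$, so \eqref{eq:quadratic} converges to $-\int\mathbf M\cdot\nabla\tr\phi$, where
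\begin{equation}\label{eq:flux}
\mathfrak g\mathbf M=\sum_{j=1}^d\frac{A_j^2-A_{d+j}^2}{2\lambda_j}\,e_j .
\end{equation}

\textbf{Step 4: Choice of the amplitudes.} Since $h$ has zero mean, $h=\nabla\cdot\mathbf M$ for some $\mathbf M\in C_c^\infty((0,T)\times\omega_1;\R^d)$. Every test function $\varphi$ equals $(\varphi_0+\varphi/4)^2-(\varphi_0-\varphi/4)^2$, where $\varphi_0$ is a cutoff equal to $1$ on $\supp\varphi$. So \eqref{eq:flux} can be solved for the $A_j$.
\end{proof}

\subsection{Proofs of the main results}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
After a vertical translation, we may assume that the mean level is zero. The system and the coefficient $a$ are invariant under the reversal $(\eta,\psi,P)(t)\mapsto(\eta,-\psi,P)(-t)$. It is therefore enough to find, for every $T$, a controlled solution with $a>0$ on $\Gamma$ that starts at $(\eta_0,\psi_0)$ and for which $\eta$ and $\psi-\mathrm{const}$ are flat at $T$. Two such solutions on intervals of length $T/2$, the second one reversed and shifted by a constant in $\psi$, join smoothly.

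\textbf{Step 1: Runge approximation.} Let $m$ be as in Corollary~\ref{cor:NM}, and let $\eps>0$ be small. We first make $\bar\Phi$ harmonic near the surface, in the manner of \cite{HW68}. Multiply $\Delta\bar\Phi$ by a fixed cutoff function of $(y-\bar\eta)/\eps$ equal to $1$ on $[-1,1]$. By \eqref{eq:barPhi} the product is $O(\eps^\infty)$ in $C^\infty$. Subtract from $\bar\Phi$ the solution of the Dirichlet problem in $\T\times[-L,L]$ with this right side, and then cut off in time within distance $\eps$ of $0$ and $T$. The result $\Phi_\eps=\bar\Phi+O(\eps^\infty)$ satisfies the hypotheses of Proposition~\ref{prop:runge2}.

Choose $\Phi^*\in\mathscr P$ sufficiently close to $\Phi_\eps$ on the set in that proposition. Joining the two functions with a cutoff gives a function $\Phi$, zero near $t=0$ and $t=T$, such that
\begin{equation}\label{eq:Phi}
\|\Phi-\bar\Phi\|_{m+1}\le\eps^2,\qquad\Phi=\Phi^*\ \text{ near }\{x\notin\omega_1,\ |y-\bar\eta|\le\eps/4\}.
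\end{equation}

\textbf{Step 2: The ripple.} The function $h=\nu_{\bar\eta}(\Phi^*-\Phi)$ belongs to $C_c^\infty((0,T)\times\omega_1)$ and may be very large. However, $\int\nu_{\bar\eta}\Phi^*=0$ and $\nu_{\bar\eta}\bar\Phi=0$, so $\int h\,dx$ is $O(\eps^2)$ in $C^m(I)$. Fix $\rho_1\in C_c^\infty(\omega_1)$ with $\int\rho_1=1$, and apply Proposition~\ref{prop:second} to $h-\rho_1\int h$. With $r=r^k$, set
\[
S=\cS[r]-\cS[0],\qquad\ell=\cI[r]-\cI[0]-\int h\tr\pi^0(\cdot).
\]
For large $k$, the parameter $q=(\Phi,S,\ell)$ satisfies $\|q-\bar q\|_m\le C\eps^2$, with $C$ independent of $\eps$. Let $\xi$ be given by Corollary~\ref{cor:NM}, and let $\eta=\bar\eta+\cC\xi$. For small $\eps$ we have $|\eta-\bar\eta|\le C\eps^2\le\eps/4$.

\textbf{Step 3: The exact solution.} Put $\eta^\sharp=\eta+r$ and $n^\sharp=\eta^\sharp_t-\nu_{\eta^\sharp}\Phi^*$. Both have zero mean. Let $\phi^\sharp$ be the harmonic function of finite energy below $\eta^\sharp$ with Neumann datum $n^\sharp$ and $\int\rho\tr\phi^\sharp=0$. We write it in the coordinates $y=z+\eta+\gamma r$. Then $\psi^\sharp=\Phi^*|_{y=\eta^\sharp}+\tr\phi^\sharp$ is smooth, and $\eta_t^\sharp=G(\eta^\sharp)\psi^\sharp$.

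We compare $\phi^\sharp$ with the function $\phi$ in the definition \eqref{eq:T} of $u_2$. On $\omega_2$ we have $\eta=\bar\eta$, hence $n^\sharp=n^r$ and $\eta_t-\nu_\eta\Phi=n^0+h$. Outside $\omega_2$ we have $n^\sharp=\eta_t-\nu_\eta\Phi$, by \eqref{eq:Phi}. Test the equation of $\phi^\sharp$ with $\pi^rv$ and that of $\phi$ with $\pi^0v$. We find that both functions solve
\[
E_{\rm out}(\varphi,v)+\int\rho\tr\varphi\int\rho\tr v+\cS[r](\varphi,v)=\int_{\T\setminus\omega_2}n^\sharp\tr v+\cI[r]v\qquad(v\in\cH),
\]
where $E_{\rm out}$ is the part of $E_\eta$ outside $Q$. Subtracting and taking $v=\phi^\sharp-\phi$ shows that $\phi^\sharp=\phi$ outside $Q$.

By \eqref{eq:outside}, it follows that $(\eta^\sharp,\psi^\sharp,\eta_t^\sharp)=(\zeta,\psi,n)$ near $\Gamma$. Hence $a>0$ on $\Gamma$. By \eqref{eq:F} and Corollary~\ref{cor:NM}, $\cB(\eta^\sharp,\psi^\sharp)$ depends only on $t$ on $\Gamma$. After adding a function of $t$ to $\psi^\sharp$, the pressure $P^\sharp:=-\cB(\eta^\sharp,\psi^\sharp)$ vanishes on $\Gamma$, and \eqref{eq:ww} holds.

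Finally, $\eta^\sharp-\bar\eta$ is flat at $0$ and $T$. At $t=0$ this gives $\eta^\sharp=\eta_0$ and $G(\eta_0)\psi^\sharp=G(\eta_0)\psi_0$, so $\psi^\sharp(0)=\psi_0$ after adding a constant. At $t=T$ the function $\eta^\sharp$ is flat. Then $\nabla\psi^\sharp$ is flat by the first equation of \eqref{eq:ww}, and $\psi^\sharp_t$ is flat by the second equation on $\Gamma$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:unique}]
Choose $\Theta$ with $a+\Theta>0$ along $(\eta,\psi)$. Suppose that another smooth solution agrees with it up to a time $t_0<T$. The equations determine all time derivatives at $t_0$, so $\sigma=\eta'-\eta$ is flat there. It also has zero mean. Both $\eta$ and $\eta'$ are zeros of
\[
\zeta\mapsto\Pi\big[\cB(\zeta,N_\zeta\zeta_t)+P+\Theta(\zeta-\eta)\big].
\]
The derivative of this map at $\eta$ is \eqref{eq:L} with $\Phi=0$ and $\beta=\beta'=0$, and the last estimate of Proposition~\ref{prop:linear} applies to it. Taylor's formula and interpolation give, for suitable $m,m'$ and with norms over $[t_0,t_0+\tau]$,
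\[
\sup_t\|\sigma\|_{L^2}\le C\|\sigma\|_{C^m}^2\le C\|\sigma\|_{C^{m'}}\sup_t\|\sigma\|_{L^2}.
\]
The constants do not depend on small $\tau$, since $\sigma$ extends smoothly by zero to the left. As $\|\sigma\|_{C^{m'}}\to0$ when $\tau\to0$, we get $\sigma=0$ for small $\tau$. The equations then give $\psi'=\psi$ on the same interval. So the two solutions agree on all of $I$.
\end{proof}

\section{Construction of the relaxed solution}\label{sec:relaxed}

Once $\eta$ and $P$ are given, $\cB(\eta,\psi)=-P$ is a Hamilton--Jacobi equation $\psi_t=\mathsf H(t,x,\nabla\psi)$. Its characteristics are the integral curves of $V$. Along them, with $\mathsf H=\mathsf H(t,x,v)$,
\begin{equation}\label{eq:riccati}
\tfrac d{dt}\nabla\psi=\mathsf H_x,\qquad\tfrac d{dt}\nabla^2\psi=\mathsf H_{xx}+\mathsf H_{xv}\nabla^2\psi+\nabla^2\psi\,\mathsf H_{vx}+\nabla^2\psi\,\mathsf H_{vv}\nabla^2\psi,
\end{equation}
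and a smooth solution persists as long as $\nabla\psi$ and $\nabla^2\psi$ stay bounded.

Applying \eqref{eq:dB} to translations in $x$ gives $\nabla\cB=D_tV+a\nabla\eta$. Since $B=D_t\eta$, it follows that if $\cB=0$ on $\Gamma$, then
\begin{equation}\label{eq:taylor}
(1+|\nabla\eta|^2)\,a=g+\eta_{tt}+2V\cdot\nabla\eta_t+\nabla^2\eta(V,V)\quad\text{on }\Gamma.
\end{equation}

In this section we allow the gravity to be any function of $t$. If $(\eta,\psi)$ is a relaxed solution for the gravity $g+H''(t)$, then substitution shows that
\begin{equation}\label{eq:frame}
\big(\eta+H,\ \psi+H'\eta+c(t)\big),\qquad c'=\tfrac12H'^2-gH,
\end{equation}
is a relaxed solution for the gravity $g$, with the same $V$ and $a$. We may therefore work with zero gravity, and we do so unless stated otherwise. Relaxed solutions are then preserved by \eqref{eq:frame} with affine $H$, and by $(\eta,\psi)(t)\mapsto(\eta,\Lambda\psi)(\Lambda t)$ for $\Lambda\ne0$. We call a solution \emph{level} if it is independent of $x$. This means $\eta=H(t)$ with $H''>0$.

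Fix $f\in C^\infty(\T;[1,2])$ without critical points in $\Gamma$. To obtain it, move the finitely many critical points of a Morse function into $\omega$ by a diffeomorphism.

\begin{lem}[Matching]\label{lem:match}
Let $\mathsf H_\eps\to\mathsf H_0$ in $C^\infty_{\rm loc}$, with $\mathsf H_\eps=\mathsf H_0$ for $t$ near $t_1$ and $t_2$. Let $\psi^*$ be a smooth solution for $\mathsf H_0$ on $[t_1,t_2]\times\T$ whose characteristics all meet $\omega$. For small $\eps$ there are smooth functions $\psi_\eps\to\psi^*$ that equal $\psi^*$ near $t_1$ and $t_2$ and satisfy $\partial_t\psi_\eps=\mathsf H_\eps(t,x,\nabla\psi_\eps)$ on $\Gamma$.
\end{lem}

\begin{proof}
Let $\psi^0$ and $\psi^+$ be the solutions for $\mathsf H_\eps$ that equal $\psi^*$ at $t_1$ and at $t_2$, respectively. Let $X^\eps_t$ be the characteristic flow of $\psi^+$, starting from time $t_1$. By compactness there are closed balls $D_1,\dots,D_l$ covering $\T$ and times $t_1<s_1<\dots<s_l<t_2$ with $X^0_{s_i}(D_i)\subset\omega$. Take $\kappa_i\in C_c^\infty(\omega)$ equal to $1$ near $X^0_{s_i}(D_i)$.

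Let $\psi^i$ be the solution for $\mathsf H_\eps$ that equals $\psi^{i-1}+\kappa_i(\psi^+-\psi^{i-1})$ at time $s_i$. For small $\eps$ all these solutions exist on $[t_1,t_2]$, and they converge to $\psi^*$ in $C^\infty$. By uniqueness along characteristics and induction, $\psi^i=\psi^+$ near $X_t^\eps(D_1\cup\dots\cup D_i)$. Hence $\psi^l=\psi^+$. Also $\psi^i=\psi^{i-1}$ on $\Gamma$ for $t$ in a fixed neighborhood of $s_i$. We define $\psi_\eps$ by passing from $\psi^{i-1}$ to $\psi^i$ with a time cutoff in that neighborhood.
\end{proof}

\begin{lem}[Levelling]\label{lem:level}
Let $(\eta^0,\psi^0)$ be a relaxed solution near $t=t_0$. It can be modified for $t>t_0$ so that it is flushing on an arbitrarily short interval $[t_0,t_2]$ and level near $t_2$.
\end{lem}

\begin{proof}
\textbf{Step 1: Flattening the surface.} Let $P=-\cB(\eta^0,\psi^0)$. For small $\eps$ put $t_1=t_0+\eps$. Let $\lambda=0$ for $t\le t_0$, and
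\[
\lambda(t)=-\eps\log\big(1-Ae^{-1/(t-t_0)}\big)\quad\text{for }t>t_0,
\]
with $A$ chosen so that $\lambda(t_1)=1$. On $[t_0,t_1]$ we have
\begin{equation}\label{eq:lambda}
\eps\lambda''\ge\lambda'+\lambda'^2,\qquad\text{hence}\qquad\lambda+\int_{t_0}^t\lambda'^2\le\eps\lambda' .
\end{equation}
Set $\eta=(1-b(\lambda))\eta^0+L_0\lambda$, where the constant $L_0$ satisfies $L_0-b'\eta^0\ge1$. Solve $\cB(\eta,\psi)=-P$ with $\psi=\psi^0$ for $t\le t_0$.

The Hamiltonian is a quadratic polynomial in $(v,\lambda')$ whose coefficients are bounded in $C^2_x$, uniformly in $\eps$. Let $m(t)=\sup_x(|\nabla\psi|+|\nabla^2\psi|)$. As long as $m\le m(t_0)+1+\lambda'$, the right sides in \eqref{eq:riccati} are $O(1+\lambda'^2)$. Then \eqref{eq:lambda} gives $m\le m(t_0)+C\eps(1+\lambda')$. For small $\eps$ the solution therefore exists up to $t_1$ and slightly beyond.

The equation also gives $\partial_t\nabla\psi=O(1+\lambda'^2)$, so $|\nabla\psi-\nabla\psi^0|\le C\eps(1+\lambda')$. The right side of \eqref{eq:taylor} thus differs from its positive value for $(\eta^0,\psi^0)$ by
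\[
(L_0-b'(\lambda)\eta^0)\lambda''+O(\eps+\lambda'+\lambda'^2).
\]
By \eqref{eq:lambda}, $a>0$ on $\Gamma$ if $\eps$ is small. Near $t_1$ we have $\eta=H(t):=L_0\lambda(t)$, with $H''>0$.

\textbf{Step 2: Stopping the horizontal motion.} Near $t_1$, our solution is the image under \eqref{eq:frame} of a pair $(0,\tilde\psi)$ with $\tilde\psi_t+\frac12|\nabla\tilde\psi|^2=-P$. Fix $t_2>t_1$. Choose smooth $\psi^*,P^*$ on $[t_1,t_2]\times\T$ that equal $\tilde\psi,P$ near $t_1$ and vanish near $t_2$, with $P^*=0$ on $\Gamma$. We also require that $\psi^*$ be a large multiple of $f$ on the middle third of the interval. Then every integral curve of $\nabla\psi^*$ meets $\omega$.

The function $h=\psi^*_t+\frac12|\nabla\psi^*|^2+P^*$ vanishes outside a compact interval $J\subset(t_1,t_2)$. Take a new small $\eps$, and continue $H$ so that $H''>0$ everywhere and $H''=1/\eps$ on $J$. For the gravity $H''$, the equation $\cB(-\eps h,\psi)=-P^*$ reads
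\[
\psi_t+\tfrac12|\nabla\psi|^2+P^*-h=O(\eps^2).
\]
Lemma~\ref{lem:match} gives a solution $\psi_\eps$ on $\Gamma$, and the pair $(-\eps h,\psi_\eps)$ is flushing for small $\eps$. The right side of \eqref{eq:taylor} is $1/\eps+O(\eps)$ on $J$ and $H''$ elsewhere, so $a>0$. The pair vanishes near $t_2$. We conclude by applying \eqref{eq:frame}.
\end{proof}

After levelling, the surface may be rising very fast. No surface particle over $\Gamma$ can be slowed down, since $a>0$. We slow the surface by replacing its particles, using a steady stream.

\begin{lem}[A steady stream]\label{lem:steady}
There is a relaxed solution $(\eta_s(x),\varphi(x)-t/2)$ with $V\cdot\nabla f>0$ on $\Gamma$.
\end{lem}

\begin{proof}
Let $\eta_s=\eps e^{f/\eps}$ and $\varphi=\eta_s+\varphi_1$. The equation $\cB=0$ is equivalent to
\[
2\nabla\eta_s\cdot\nabla\varphi_1+|\nabla\varphi_1|^2+|\nabla\eta_s\wedge\nabla\varphi_1|^2=1 .
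\]
We look for $\varphi_1(x)=u(f(x),x)$, with $u=u(\lambda,x)$ defined on $[1,2]\times\T$. Write $\mu=e^{-\lambda/\eps}$, $u_\lambda=\mu s$ and $\nabla_xu=\mu v$. It suffices that
\[
2\nabla f\cdot(s\nabla f+v)+|\nabla f\wedge v|^2+\mu^2|s\nabla f+v|^2=1\quad\text{for }x\in\Gamma.
\]
For $x$ near $\Gamma$, $|v|\le2$ and small $\mu$, the implicit function theorem gives a smooth solution $s=F(x,v,\mu)$. Extend $F$ to all $x$ by a cutoff, and solve
\[
u_\lambda=\mu F(x,\nabla u/\mu,\mu),\qquad u|_{\lambda=2}=0,
\]
for decreasing $\lambda$. As long as $|\nabla u|+|\nabla^2u|\le\mu$, the right sides in \eqref{eq:riccati} are $O(\mu)$. Since $\int_\lambda^2\mu\le\eps\mu(\lambda)$, we then have $|\nabla u|+|\nabla^2u|\le C\eps\mu$. For small $\eps$ the solution therefore exists on $[1,2]$, and $v=O(\eps)$.

On $\Gamma$, with $\mu=e^{-f/\eps}$, we obtain
\begin{gather*}
V=(\mathrm{Id}+\nabla\eta_s\otimes\nabla\eta_s)^{-1}\nabla\varphi=\mu\Big(\frac{\nabla f}{|\nabla f|^2}+O(\eps)\Big),\\
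\nabla^2\eta_s=\mu^{-1}\big(\eps^{-1}\nabla f\otimes\nabla f+\nabla^2f\big).
\end{gather*}
Hence $V\cdot\nabla f>0$ and $\nabla^2\eta_s(V,V)>0$ for small $\eps$. By \eqref{eq:taylor}, $a>0$.
\end{proof}

\begin{lem}[Braking]\label{lem:brake}
There is a relaxed solution on some interval $[0,\tau]$ that is level near both ends, with $H'(0)=-H'(\tau)>0$.
\end{lem}

\begin{proof}
The steady stream is flushing on a sufficiently long interval. Let $0\le\varsigma\not\equiv0$ be a test function in that interval. Keep the surface $\eta_s$ and the pressure, and change the gravity to $-\eps\varsigma(t)$. For small $\eps$, Lemma~\ref{lem:match} and \eqref{eq:taylor} give a relaxed solution for this gravity that equals the steady stream near both ends. Apply \eqref{eq:frame} with $H''=-\eps\varsigma$. We get a solution for zero gravity that begins as the steady stream and ends as the same stream moving downwards with speed $c_1=\eps\int\varsigma$. Repeating this $l$ times produces the downward speed $lc_1$.

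Lemma~\ref{lem:level} gives a solution leading from the steady stream to a level solution. Applied to the time reversed stream, it also gives one leading from a level solution to the steady stream. We attach these two fixed pieces at the ends, using \eqref{eq:frame} with affine $H$. The result satisfies $H'(\tau)-H'(0)=C-lc_1$, with $C$ independent of $l$. Take $l$ large, and apply \eqref{eq:frame} once more with a suitable affine function.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:relaxed}]
We start with the true gravity $g>0$. The system \eqref{eq:ww} with $P=0$ and data $(\eta_0,\psi_0)$ has a formal power series solution in $t$. By Borel's lemma, choose $\eta$ with this Taylor series. Solve $\cB(\eta,\psi)=0$, $\psi(0)=\psi_0$, for small $|t|$. Then $\psi$ has the formal series too, so $\eta_t-G(\eta)\psi$ is flat at $0$.

We have $a>0$ at $t=0$ by the argument of Wu \cite{Wu99}, which we recall. If $\phi$ is the harmonic extension of $\psi$, the interior pressure $-(\phi_t+\frac12|\nabla\phi|^2+gy)$ is superharmonic. At $t=0$ it vanishes on the surface and tends to $+\infty$ with the depth. Its $y$-derivative at the surface is $-a$, which is negative by Hopf's lemma. So $(\eta,\psi)$ is a relaxed solution for small $|t|$.

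Pass to zero gravity by \eqref{eq:frame} with $H=gt^2/2$. The state of rest becomes the level solution $H_+=gt^2/2$. By Lemma~\ref{lem:level} with a small $t_0>0$, our solution continues to a flushing one that equals a level solution $H_-$ near some time $t_-<T/4$.

Speed up the solution of Lemma~\ref{lem:brake} by a large factor $\Lambda$, let it start at time $T/2$, and raise it by $\sqrt\Lambda$. At its two ends the heights are $\sqrt\Lambda+O(1)$, and the slopes are $c_2\Lambda$ and $-c_2\Lambda$ for a fixed $c_2>0$. Two germs with $H''>0$ can be joined by a smooth function with $H''>0$ whenever the slope of the chord is larger than the left slope and smaller than the right slope. The chord from $H_-$ at $t_-$ to the braking piece has slope comparable to $\sqrt\Lambda$. The chord from the braking piece to $H_+$ at $3T/4$ has slope comparable to $-\sqrt\Lambda$. For large $\Lambda$, both gaps can therefore be filled with level solutions.

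Return to the gravity $g$, and replace $\eta$ by $\bar\eta=\eta-\rho\int\eta$. The correction is supported in $\omega$, is flat at $t=0$, and vanishes for $t\ge3T/4$. It does not affect the flushing property, which only says that no integral curve stays in $\Gamma$.
\end{proof}

\appendix

\section{Well-posedness of the linear system}\label{sec:linear}

We prove Proposition~\ref{prop:linear}. Write \eqref{eq:system} as $U_t=\mathcal GU+F$, where $\mathcal G$ has order $1$ on $\cV$.

\textbf{Step 1: Energy estimate.} The operator $\cK:\cV\to\cV'$ is symmetric and uniformly coercive. By Lemma~\ref{lem:calculus}(a),
\[
[D_t,\cK]=\cK_t+\sum_j\big(V_j[\partial_j,\cK]+[V_j,\cK]\partial_j\big)
\]
is bounded from $\cV$ to $\cV'$; here $V_j$ are the components of $V$. The constant matrix in \eqref{eq:system} is antisymmetric, so
\[
\frac d{dt}\langle\cK U,U\rangle=2\langle\cK U,RU+F\rangle+\langle[D_t,\cK]U,U\rangle+\langle\cK U,(\nabla\cdot V)U\rangle .
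\]
The right side is $O(\|U\|_\cV^2+\|F\|_\cV^2)$. Gr\"onwall's inequality gives the last estimate of the proposition, and uniqueness.

\textbf{Step 2: Higher derivatives.} Let $U$ be flat at $0$, and put $U_j(t)=\sum_{|\alpha|\le j}\|\partial^\alpha U(t)\|_\cV$. For $|\alpha|\le m$, the function $\partial^\alpha U$ has zero initial value and solves the system with source $\partial^\alpha F+[\partial^\alpha,\mathcal G]U$. After increasing $c$ by one,
\[
\|[\partial^\alpha,\mathcal G]U\|_\cV\le C\sum_{j\le m}M_{m-j}U_j .
\]
Since $M_0$ is bounded, Step 1 and induction on $m$ give \eqref{eq:tame}. By interpolation, this is a tame estimate.

\textbf{Step 3: Existence.} Add $\eps\Delta_xU$ to the right side. As $\mathcal G$ has order $1$, Duhamel's formula gives a smooth solution that is flat at $0$. Moreover,
\[
\langle\cK U,\Delta_xU\rangle=-\sum_j\big(\langle\cK\partial_jU,\partial_jU\rangle+\langle[\partial_j,\cK]U,\partial_jU\rangle\big)\le C\|U\|_\cV^2 .
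\]
So the estimates above are uniform in $\eps$, and we may let $\eps\to0$. Smooth tame dependence follows from (H1). Reversing time gives $\sigma^+$. The same proof, with $\cV=L^2$ and $\cK=1$, applies to the transport equation $D_t\theta'=h_0$.

\section{Some discussions}\label{sec:disc}

The sign condition $a>0$ cannot be required inside $\omega$ in Theorem~\ref{thm:main}. The height of a surface particle has second derivative $D_tB=a-g$. If $a\ge0$ everywhere and the fluid starts from rest with $\eta_0=0$, then $\eta(T)\ge-gT^2/2$, which excludes every target with a deeper trough. This is the reason for the feedback in Corollary~\ref{cor:unique}. We do not claim uniqueness for the Cauchy problem without that feedback.

The infinite depth is used in Section~\ref{sec:relaxed}. There the surface over $\Gamma$ is raised by a large amount, and the volume is restored by lowering the surface over $\omega$. A bottom would prevent this, and we leave the case of finite depth open. We also give no bound on the size of the control, since the Runge approximations in Section~\ref{sec:runge} are qualitative.

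\end{document}
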